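\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\let\mc\mathcal
\let\on\operatorname
\let\der\partial
\let\ox\otimes
\let\al\alpha
\let\la\lambda
\let\leq\leqslant
\let\geq\geqslant
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\B{{\mc B}}
\def\D{{\mc D}}
\def\F{{\mc F}}
\def\G{{\mc G}}
\def\cH{{\mc H}}
\def\J{{\mc J}}
\def\K{{\mc K}}
\def\cL{{\mc L}}
\def\N{{\mc N}}
\def\cO{{\mc O}}
\def\cP{{\mc P}}
\def\Q{{\mc Q}}
\def\R{{\mc R}}
\def\cS{{\mc S}}
\def\V{{\mc V}}
\def\fa{{\mathfrak a}}
\def\g{{\mathfrak g}}
\def\h{{\mathfrak h}}
\def\slt{{\mathfrak{sl}_2}}
\def\An{{A^\natural}}
\def\Drat{{\D_{\rm rat}}}
\def\gr{\on{gr}}
\def\End{\on{End}}
\def\Hom{\on{Hom}}
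\def\Id{\on{Id}}
\def\codim{\on{codim}}

\begin{document}

\title[Generalized Lam\'e operators and Bloch varieties]
{Generalized Lam\'e operators and functions\\ on Bloch varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a matrix differential operator on an abelian variety, with constant scalar
principal symbol and with apparent poles. We prove that it is algebraically integrable.
After inverting one element, we identify an algebra of its integrals with the algebra of
functions on an affine scheme of Bloch multipliers. In particular, we prove the conjecture
of O.\,Chalykh, P.\,Etingof, A.\,Oblomkov of 2003 that every generalized Lam\'e operator is
algebraically integrable. The results also apply to the elliptic KZB operator of any simple
Lie algebra.
\end{abstract}

\keywords{Commuting differential operators, algebraic integrability, Bloch eigenfunctions,
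KZB operators, Fourier--Mukai transform}
\subjclass[2020]{81R12, 14H70, 14F10, 17B80}

\maketitle

{\small\tableofcontents\par}

\section{Introduction}

Let $\B$ be an algebra of commuting linear operators on a vector space. One would like to
present $\B$ as the algebra $\cO(X)$ of functions on a scheme $X$, in such a way that the
vector space becomes the regular representation of $\cO(X)$. The points of $X$ then label
the joint eigenvalues. In \cite{STV} such a presentation is called a {\it geometrization}.

For the Gaudin model, the vector space is finite-dimensional and $X$ is an intersection of
Schubert varieties \cite{MTV}. Slinkin, Thompson, and Varchenko \cite{STV} turned to
commuting differential operators. They studied the trigonometric $\slt$ KZB operators on the
finite-dimensional eigenspaces $E[\mu]$ of one of them, $H_0$, and geometrized these spaces
by pairs of quasi-polynomials. They left two questions. How does one geometrize commuting
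differential operators in general? What replaces the spaces $E[\mu]$ when the coefficients
are elliptic?

In this paper we start from a single operator with elliptic coefficients, subject to a local
condition at its poles. From it we construct the commuting operators, the scheme $X$, and the
analogs of the spaces $E[\mu]$.

\smallskip
The main difficulty is the existence of the commuting operators. A Schr\"odinger operator
$L=-\Delta+u(x)$ in $n$ variables is {\it algebraically integrable} if it belongs to an
$n$-dimensional commutative algebra of differential operators whose generic joint eigenspaces
are one-dimensional, see \cite{K1, CV, BEG}. For $n=1$ and elliptic $u$, Gesztesy and Weikard
\cite{GW} proved that this happens exactly when all solutions of $L\psi=\epsilon\psi$ are
meromorphic for all $\epsilon$.

In higher dimensions the absence of monodromy is expressed by the quasi-invariance conditions
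\eqref{qi} on the hyperplanes where $u$ has poles. For rational and trigonometric potentials
these conditions imply algebraic integrability, see \cite{C1, CFV, C2}. An operator with an
elliptic potential that satisfies them is called a {\it generalized Lam\'e operator}. Chalykh,
Etingof, and Oblomkov \cite{CEO} conjectured that every generalized Lam\'e operator is
algebraically integrable. They proved this for the operators that are already known to be
Liouville integrable, such as the Calogero--Moser operators of root systems, and for the known
two-dimensional examples. To our knowledge the general case has remained open.

\smallskip
We prove the conjecture in the following more general form. Let $A$ be an abelian variety of
dimension $n$. Let
\[
L\,=\,p(\der)\Id\,+\,(\text{terms of order at most } \deg p-2)
\]
be a differential operator with meromorphic coefficients on a direct sum of flat line bundles
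on $A$. Here $p$ is a homogeneous polynomial with linearly independent partial derivatives.
We say that the poles of $L$ are {\it apparent} if there is a divisor, with local equation
$y$, such that all the operators
\[
y\,L^j\,y,\qquad j=0,1,2,\dots,
\]
have holomorphic coefficients. Generalized Lam\'e operators have this property. So does the
elliptic KZB operator $H_0$ of any simple Lie algebra.

We show that such an operator $L$ commutes with pairwise commuting differential operators
$P_0,P_1,\dots,P_n$ whose principal symbols are the scalars
\begin{equation}
\label{symb}
f(\xi),\quad f(\xi)\,\xi_1,\quad\dots,\quad f(\xi)\,\xi_n
\end{equation}
for some nonzero polynomial $f$. In fact, the symbols of the commuting operators fill a
subspace of density one in the space of all polynomials, see Theorem \ref{thm main}.

\smallskip
The algebra $\B$ that we construct is geometrized by Bloch multipliers. Let $\An$ be the moduli
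space of line bundles with flat connection on $A$. Its points are the characters $\chi$ of the
period lattice. To every $\chi$ we assign a finite-dimensional space $E[\chi]$ of Bloch functions
with multiplier $\chi$. This space is preserved by every operator that commutes with $L$. We find
an $n$-dimensional affine subscheme $X\subset\An$ and an operator $P\in\B$ such that
\[
\B[P^{-1}]\,\cong\,\cO(X),
\]
and the joint eigenspace of $\B$ at $\chi\in X$ is $E[\chi]$, see Theorems \ref{thm iso} and
\ref{thm eig}. Suppose that the line bundles are pairwise nonisomorphic, for example, that $L$ is
scalar. Then $\B$ is the whole centralizer of $L$, and the space of distributions supported at a
point becomes the regular representation of $\cO(X)$ once $P$ is inverted, see Theorem \ref{thm reg}.

The geometrization is thus birational. We do not claim that $\B$ is finitely generated, or that
the symbols of its elements have no common nonzero root, and we give no bound for the degree of $f$.

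\smallskip
The proof has three steps. The operator $L$ determines a coherent $\D$-module $\N$ on $A$, which
looks like the free module in a generic cotangent direction. Therefore the Fourier--Mukai transform
of $\N$ has a simple form at generic points at infinity of $\An$. Finally, we count. Functions on the
support of the transform with a pole of order at most $k$ form a space whose dimension grows like
$k^n$, while the obstructions to turning them into differential operators grow at most like $k^{n-1}$.

Several ingredients are known. Conditions at the poles were encoded by ideals of differential
operators in \cite{CH, BW, BC}. The iterated commutators in Section \ref{sec symN} come from Berest's
formula \cite{Be}, as used in \cite{C1, CFV}. Nakayashiki \cite{N} used the Fourier--Mukai transform
to construct commuting matrix operators from given spectral data. For $n=1$, Ben-Zvi and Nevins
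\cite{BN} showed that the transform takes such ideals to sheaves on Krichever's spectral curves
\cite{K2}. The new point is the count, which needs no information about the transform in the special
directions at infinity.

\smallskip
It is natural to ask for a version of these results in which the coupling constants at the mirrors of
a reflection group are arbitrary. In the rational case such a theory is developed in \cite{BC}.

\medskip
Section \ref{sec 2} introduces apparent poles and the two main examples. In Section \ref{sec 3} we
define the module $\N$ and the spaces $E[\chi]$. Section \ref{sec 4} describes the transform of $\N$ at
infinity. In Section \ref{sec 5} we construct the commuting operators, and in Section \ref{sec 6} we
geometrize them. Section \ref{sec 7} returns to the examples.

\section{Operators with apparent poles}
\label{sec 2}

\subsection{Operator $L$}
\label{sec L}

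Let $A=\fa/\Gamma$ be a complex abelian variety of dimension $n\geq1$. Let $x_1,\dots,x_n$ be linear
coordinates on $\fa$, let $\der_i=\der/\der x_i$, and let $\xi_1,\dots,\xi_n$ be the dual coordinates on
$\fa^*$.

A character $\chi:\Gamma\to\C^\times$ defines a line bundle $\cL_\chi$ with flat connection. Its sections
are the functions on $\fa$ such that $\psi(x+\gamma)=\chi(\gamma)\psi(x)$ for $\gamma\in\Gamma$. This
identifies the characters with the points of the moduli space $\An$ of line bundles with flat
connection. We always use the algebraic structure of that moduli space.

Fix characters $\chi_1,\dots,\chi_N$ and set
\[
\V=\cL_{\chi_1}\oplus\dots\oplus\cL_{\chi_N}.
\]
An {\it operator} is a finite sum $\sum_\beta U_\beta(x)\der^\beta$, where the $U_\beta$ are meromorphic,
hence rational, sections of $\End\V$. For an operator of order at most $k$, the {\it symbol of order}
$k$ is $\sum_{|\beta|=k}U_\beta\xi^\beta$. A {\it Bloch function with multiplier} $\chi$ is a meromorphic
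section of $\V\ox\cL_\chi$. Operators act on Bloch functions.

We study an operator of the form
\begin{equation}
\label{L}
L\,=\,p(\der)\Id\,+\sum_{|\beta|\leq d-2}U_\beta(x)\,\der^\beta ,
\end{equation}
where $p(\xi)$ is a homogeneous polynomial of degree $d\geq2$, and the polynomials
$\der p/\der\xi_1$, \dots, $\der p/\der\xi_n$ are linearly independent.

\subsection{Apparent poles}

The poles of $L$ are called {\it apparent} if there is an effective divisor $D$ on $A$ such that
\begin{equation}
\label{app}
L^j\,\V(-D)\,\subset\,\V(D)\qquad\text{for all } j\geq0 .
\end{equation}
Equivalently, if $y$ is a local equation of $D$, then all the operators $yL^jy$ have regular
coefficients. In particular, the poles of $L$ lie on $D$.

\begin{lem}
\label{lem crit}
Assume that every irreducible component of the polar divisor of $L$ contains a point with the following
property. For a reduced local equation $y$ of the component, there are an integer $m\geq0$ and a vector
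space $\Q$ of germs of meromorphic sections of $\V$ at that point such that
\[
y^m\V\,\subset\,\Q\,\subset\,y^{-m}\V,\qquad L\Q\subset\Q .
\]
Then the poles of $L$ are apparent.
\end{lem}

\begin{proof}
The operator $y^mL^jy^m$ takes holomorphic germs to holomorphic germs. Applying it to polynomials, we
see that its coefficients are holomorphic at the chosen point. So they have no pole along the component.
Take for $D$ the sum of the components with the multiplicities $m$.
\end{proof}

\subsection{Generalized Lam\'e operators}
\label{sec Lame}

Let $\fa$ have a nondegenerate symmetric bilinear form, with Laplacian $\Delta$. Let $u$ be a meromorphic
function on $A$ whose poles in $\fa$ lie on nonisotropic hyperplanes. Assume that for each of these
hyperplanes there is an integer $m>0$ such that near its generic point
\begin{equation}
\label{qi}
u\,=\,\frac{m(m+1)}{y^2}+\sum_{k\geq0}u_k(x')\,y^k,\qquad u_1=u_3=\dots=u_{2m-1}=0 .
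\end{equation}
Here $(y,x')$ are orthonormal affine coordinates in which the hyperplane is $y=0$. Then $L=-\Delta+u$ is
called a {\it generalized Lam\'e operator}. In \cite{CEO} the potential is a finite sum
$\sum_\al c_\al\wp(\al(x))$ with affine-linear functions $\al$, and $A$ is isogenous to a power of an
elliptic curve.

For an integer $k$, denote by $\Q_k$ the space of germs of the form $y^kh(x',y^2)$ with holomorphic $h$.

\begin{lem}
\label{lem Lame}
The poles of a generalized Lam\'e operator are apparent.
\end{lem}

\begin{proof}
Set $\Q=\Q_{-m}+\Q_{m+1}$. This space contains all germs divisible by $y^m$. The operator
$-\der_y^2+m(m+1)y^{-2}$ kills $y^{-m}$ and $y^{m+1}$, so it preserves both summands. So do the Laplacian
in $x'$ and the even part of $\sum u_ky^k$. The odd part is divisible by $y^{2m+1}$, and hence maps $\Q$ to
$\Q$. Now apply Lemma \ref{lem crit}.
\end{proof}

\subsection{Elliptic KZB operator}
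\label{sec KZB}

Let $\g$ be a simple Lie algebra with an invariant form and a Cartan subalgebra $\h$. Choose root vectors
with $(e_\al,e_{-\al})=1$, and let $\Omega_0\in\h\ox\h$ be the tensor of the form. Let
$V=V_1\ox\dots\ox V_r$ be a tensor product of finite-dimensional $\g$-modules, with zero weight subspace
$V[0]$. Fix $\tau$ with $\on{Im}\tau>0$, and numbers $z_1,\dots,z_r$ that are distinct modulo $\Z+\tau\Z$.

Let $\theta$ be the odd Jacobi theta function with $\theta'(0)=1$. Set
\[
\kappa(w)=\frac{\theta''(w)}{2\theta(w)},\qquad
\varphi(y,w)=-\frac{\der}{\der y}\,\frac{\theta(w-y)}{\theta(w)\theta(y)} .
\]
Both functions are regular at $w=0$. We have
\begin{gather}
\label{phi1}
\varphi(y+1,w)=\varphi(y,w),\qquad \varphi(y+\tau,w)=e^{2\pi iw}\varphi(y,w),\\
\label{phi2}
\varphi(y,w)=y^{-2}-\kappa(w)+\theta'''(0)/6+O(y).
\end{gather}
The KZB operator $H_0$ acts on $V[0]$-valued functions of $\la\in\h$ by the formula
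\[
4\pi i\,H_0=\Delta+U(\la),\qquad
U=\sum_{s,t=1}^r\Big[\kappa(z_s-z_t)\,\Omega_0^{(s,t)}
-\sum_\al\varphi(\al(\la),z_s-z_t)\,e_\al^{(s)}e_{-\al}^{(t)}\Big],
\]
see \cite{FW, FV, ThV}.

Let $\Lambda\subset\h$ be the coweight lattice and $A=\h/(\Lambda+\tau\Lambda)$. Let $\V$ be the bundle whose
sections are the $V[0]$-valued functions with
\begin{equation}
\label{VKZB}
\psi(\la+\gamma)=\psi(\la),\qquad
\psi(\la+\tau\gamma)=\exp\Big(2\pi i\sum_sz_s\gamma^{(s)}\Big)\psi(\la),\qquad\gamma\in\Lambda .
\end{equation}
It is a direct sum of flat line bundles. By \eqref{phi1}, $4\pi iH_0$ is an operator on $\V$ of the form
\eqref{L}.

\begin{lem}
\label{lem KZB}
The poles of $H_0$ are apparent.
\end{lem}

The space $\Q$ in the proof is a version of the resonance conditions of \cite{FW, FV} and of the matrix
conditions of \cite{GV}.

\begin{proof}
A root is a primitive vector of the root lattice. So every component of the polar divisor is the image of a
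hyperplane $\al(\la)=0$. Write $\la=\la'+y\al/(\al,\al)$ with $\al(\la')=0$, and take $\la'$ generic. Decompose
$V[0]=\oplus_jV[0]_j$ by the spin $j\in\Z_{\geq0}$ with respect to the subalgebra $\slt(\al)$ generated by
$e_{\pm\al}$. The operator $e_\al e_{-\al}+e_{-\al}e_\al$ acts on $V[0]_j$ as $(\al,\al)j(j+1)$. Hence
\[
\Delta+U=(\al,\al)\Big(\der_y^2-\frac{j(j+1)}{y^2}\Big)+\Delta_{\la'}+\sum_{k\geq0}y^k\,U_k(\la').
\]
We claim that $U_k$ maps $V[0]_j$ to the sum of the spaces $V[0]_{j'}$ with $|j-j'|\leq k$ and
$j-j'\equiv k\pmod2$.

The reflection in $\al$ acts on $V[0]_j$ as $(-1)^j$, and $U$ is Weyl group equivariant. This gives the
congruence. For the inequality, it is enough to check that the tensors in $\g\ox\g$ that make up $U_k$ have only
components of spin at most $k$, apart from a term that preserves $j$.

The roots $\beta\ne\pm\al$ split into $\al$-strings. A string spans an irreducible $\slt(\al)$-module $S$, and
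$\beta(\la')$ is constant along it. The string contributes a multiple of
$\sum_\beta(\beta,\al)^ke_\beta\ox e_{-\beta}$. As an element of $\End S$, this is the $k$-th power of
$\al\in\h$, so its components have spin at most $k$.

It remains to consider $\Omega_0$ and the roots $\pm\al$. For $k=0$, by \eqref{phi2}, they contribute multiples
of the invariant tensor $\Omega_0+e_\al\ox e_{-\al}+e_{-\al}\ox e_\al$ and a multiple of the operator
$e_\al e_{-\al}+e_{-\al}e_\al$. For $k\geq1$ they contribute multiples of
$e_\al\ox e_{-\al}+(-1)^ke_{-\al}\ox e_\al$. This tensor has spin $1$ if $k$ is odd, and components of spin at
most $2$ if $k$ is even. The claim is proved.

It follows that $\Delta+U$ preserves both $\oplus_j\Q_{-j}\ox V[0]_j$ and $\oplus_j\Q_{j+1}\ox V[0]_j$. Apply
Lemma \ref{lem crit} to their sum, with $m$ equal to the largest spin.
\end{proof}

\section{Module $\N$ and spaces $E[\chi]$}
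\label{sec 3}

In Sections \ref{sec 3}--\ref{sec 6}, $L$ is an operator of the form \eqref{L} that satisfies \eqref{app}.
All sheaves are algebraic.

\subsection{Admissible modules}

Let $\D$ be the sheaf of differential operators on $A$. Let $\Drat$ be the constant sheaf of differential
operators from $\V$ to $\cO$ with rational coefficients. It is a left $\D$-module, and operators on $\V$ act on
it by right multiplication.

For a divisor $G$, let $\D(G)\subset\Drat$ consist of the operators that map $\V(-G)$ to $\cO$. The module
$\D(G)\cong\D\ox\V^*(G)$ is coherent. A quasi-coherent submodule of $\Drat$ is coherent if and only if it lies in
some $\D(G)$.

Call a coherent submodule $\N\subset\Drat$ {\it admissible} if $\N L\subset\N$. By \eqref{app}, the module
\[
\N_0=\sum_{j\geq0}\D(-D)\,L^j
\]
lies in $\D(D)$. Hence it is admissible.

\subsection{Symbols of admissible modules}
\label{sec symN}

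Filter submodules of $\Drat$ by the order of operators. Then $\gr\N$ is the sheaf of symbols of sections of $\N$.
It is a graded module over $\cO[\xi]=\cO_A\ox\C[\xi]$. Introduce the derivation
\[
\vartheta=\sum_{i=1}^n\frac{\der p}{\der\xi_i}\,\frac{\der}{\der x_i},
\]
which acts on symbols through the connection on $\V^*$.

\begin{lem}
\label{lem reg}
If $\N$ is admissible, then $\vartheta(\gr\N)\subset\gr\N$ and $\gr\N\subset\V^*[\xi]$.
\end{lem}

\begin{proof}
Let $Q$ be a section of $\N$ of order $k$ with symbol $\sigma$. Then $p(\der)Q-QL$ is a section of $\N$. By
\eqref{L}, its order is at most $k+d-1$, and its symbol of order $k+d-1$ is $\vartheta\sigma$. This proves the first
statement.

Suppose that $\sigma$ has a pole of order $m>0$ along a prime divisor $y=0$. The polynomials $\der p/\der\xi_i$ are
linearly independent, so $\vartheta y$ is a nonzero polynomial in $\xi$ at the generic point of that divisor.
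Therefore $\vartheta^j\sigma$ has a pole of order $m+j$ for every $j$. This is impossible, since $\N$ lies in some
$\D(G)$.
\end{proof}

\begin{lem}
\label{lem delta}
There is a nonzero homogeneous polynomial $\delta(\xi)$ such that $\delta\,\V^*[\xi]\subset\gr\N_0$.
\end{lem}

\begin{proof}
Let $y$ be a local equation of $D$. The module $\gr\N_0$ contains $y\V^*$ and is stable under $\vartheta$. Hence it
contains $I\,\V^*[\xi]$, where $I\subset\cO[\xi]$ is the ideal generated by $y,\vartheta y,\vartheta^2y,\dots$. This
ideal does not depend on the choice of $y$.

Set $v(\xi)=\on{grad}p(\xi)\in\fa$. The zero set of $I$ in $A\times\fa^*$ consists of the pairs $(x,\xi)$ such that the
line $x+\C v(\xi)$ lies in $D$. For such a pair, the Zariski closure of the image of $\C v(\xi)$ in $A$ is a proper
abelian subvariety. There are countably many abelian subvarieties, and the image of $v$ lies in no hyperplane. So the
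zero set of $I$ does not project onto $\fa^*$. Its projection is a cone, and is closed because $A$ is projective. By
the Nullstellensatz, $I$ contains a nonzero homogeneous polynomial in $\xi$.
\end{proof}

\subsection{Largest admissible module}

\begin{lem}
\label{lem N}
There is a largest admissible module $\N$. It has the following properties:
\begin{enumerate}
\item[(i)] $\delta\,\V^*[\xi]\subset\gr\N\subset\V^*[\xi]$;
\item[(ii)] $\N=\D\ox\V^*$ over $A-D$;
\item[(iii)] $\N P\subset\N$ for every operator $P$ that commutes with $L$.
\end{enumerate}
\end{lem}

\begin{proof}
A sum of two admissible modules is admissible. By Lemma \ref{lem reg}, their modules of symbols lie in the Noetherian
module $\V^*[\xi]$. If one submodule of $\Drat$ contains another and both have the same symbols, then they are equal.
Hence a largest admissible module exists.

Property (i) follows from Lemmas \ref{lem reg} and \ref{lem delta}. Over $A-D$, the module $\N$ contains $\D\ox\V^*$ and
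has the same symbols, which gives (ii). If $P$ commutes with $L$, then $\N P$ is admissible, which gives (iii).
\end{proof}

From now on $\N$ denotes this module. Let $\mc C$ be the algebra of all operators $P$ such that $\N P\subset\N$. It
contains the centralizer of $L$. By (ii), the elements of $\mc C$ have poles only on $D$. The module $\N$ has no
$\cO$-torsion, so (ii) also shows that every endomorphism of the $\D$-module $\N$ is the right multiplication by a unique
element of $\mc C$.

\subsection{Spaces $E[\chi]$}

For $\chi\in\An$ set
\begin{equation}
\label{E}
E[\chi]=\Hom_\D(\N,\cL_\chi).
\end{equation}
By Lemma \ref{lem N}\,(ii), every such homomorphism has the form $Q\mapsto Q\psi$ for a unique Bloch function $\psi$ with
multiplier $\chi$. Thus $E[\chi]$ is the space of Bloch functions $\psi$ such that $Q\psi$ is regular for all local
sections $Q$ of $\N$.

Since $\D(-D)\subset\N$, the poles of $\psi$ are bounded by $D$. Hence $E[\chi]$ is finite-dimensional. It depends only on
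$L$ and $\chi$, and it is preserved by $\mc C$.

\section{Fourier transform of $\N$}
\label{sec 4}

\subsection{Fourier transform with parameter $\hbar$}

Let $\hat A=\on{Pic}^0(A)$. Let $M$ be the moduli space of triples $(\cL,\hbar,\nabla)$, where $\cL\in\hat A$,
$\hbar\in\C$, and $\nabla$ is an $\hbar$-connection on $\cL$, that is, $\nabla(fs)=f\nabla s+\hbar\,df\ox s$. The space $M$
is a vector bundle of rank $n+1$ over $\hat A$. The fibers of the function $\hbar$ over $1$ and $0$ are
\[
M_1=\An,\qquad M_0=\hat A\times\fa^* ,
\]
and $M-M_0\cong\An\times\C^\times$. We regard $M_0$ as lying at infinity of $\An$.

Let $\cS$ be the graded $\cO_{\hat A}$-algebra of functions on $M$. A {\it graded sheaf} on $M$ is a coherent graded
$\cS$-module $\G=\oplus_k\G_k$. Its grading is bounded below. We write $H^q(\G)_k=H^q(\hat A,\G_k)$.

Let $\R=\oplus_k\D_{\leq k}\,\hbar^k$ be the Rees algebra of $\D$. The Poincar\'e bundle $\cP$ on $A\times M$ carries the
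universal $\hbar$-connection along $A$, and hence an action of $\R$. Set
\[
\Psi(\G)=R\pi_{A*}\big(\cP\ox\pi_M^*\G\big).
\]

\begin{thm}[\cite{Mu, La, Ro, PR}]
\label{thm FM}
The functor $\Psi$ is an equivalence from the bounded derived category of graded sheaves on $M$ to that of coherent graded
$\R$-modules. It commutes with the derived restrictions to $\hbar=1$ and $\hbar=0$. At $\hbar=1$ it gives an equivalence
between the bounded derived categories of coherent sheaves on $\An$ and of coherent $\D$-modules, which takes the skyscraper
sheaf $\cO_\chi$ to $\cL_\chi$. At $\hbar=0$ it gives Mukai's equivalence between $\hat A\times\fa^*$ and $A\times\fa^*$, which
is linear over $\C[\xi]$.
\end{thm}

We recall why the graded statement holds. On each graded component, $\Psi$ is Mukai's equivalence $\Phi$ from $\hat A$ to $A$.
For a bounded coherent complex $\G$ on $\hat A$, the natural map $\R\ox\Phi(\G)\to\Psi(\cS\ox\G)$ is an isomorphism modulo
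$\hbar$. Hence it is an isomorphism, because the gradings are bounded below. By adjunction, $\Psi$ is bijective on morphisms
from $\cS\ox\G$ to any graded complex. Finally, the objects $\cS\ox\G$ and $\R\ox\Phi(\G)$, with their shifts of grading,
generate the two categories.

\subsection{Complex $\K$ at infinity}

By Lemma \ref{lem N}\,(i), the Rees module $\oplus_k\N_{\leq k}\,\hbar^k$ is coherent. Define the graded complex $\K$ on $M$ by
\[
\Psi(\K)=\oplus_k\,\N_{\leq k}\,\hbar^k ,
\]
and let $W\subset M$ be its support. An operator $P\in\mc C$ of order at most $k$ defines an endomorphism $P\hbar^k$ of degree
$k$ of the Rees module, and hence of $\K$. Every endomorphism of $\K$ of degree $k$ has this form.

Let $a_i\in\hat A$ be the class of $\cL_{\chi_i}^{-1}$, and $F=\{a_1,\dots,a_N\}$. For $a\in F$, let $\eta_a$ be the generic
point of $\{a\}\times\fa^*\subset M_0$. Its residue field is $\C(\xi)$. Below, $\eta$ denotes any of the points $\eta_a$.

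\begin{lem}
\label{lem inf}
We have
\begin{equation}
\label{W0}
W\cap M_0\,\subset\,(F\times\fa^*)\,\cup\,(\hat A\times\{\delta=0\}).
\end{equation}
The stalk $\K_\eta$ is a finitely generated $\cO_{M,\eta}$-module placed in cohomological degree zero, on which $\hbar$ acts
injectively. For $\eta=\eta_a$, the quotient $\K_\eta/\hbar\K_\eta$ is a vector space over the residue field, and its dimension
is the number of indices $i$ with $a_i=a$.
\end{lem}

\begin{proof}
Let $\K_0$ be the derived restriction of $\K$ to $M_0$. Its support is $W\cap M_0$, and its Mukai transform is $\gr\N$. Over the
set $\delta\ne0$ we have $\gr\N=\V^*[\xi]$. Hence over this set
\[
\K_0\,\cong\,\oplus_{i=1}^N\,\cO_{\{a_i\}\times\fa^*}.
\]
This gives \eqref{W0}. The remaining statements follow from Nakayama's lemma and the exact sequences
\[
0\to H^q(\K_\eta)/\hbar\to H^q((\K_0)_\eta)\to\ker\big(\hbar\,|\,H^{q+1}(\K_\eta)\big)\to0 .
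\qedhere
\]
\end{proof}

\begin{lem}
\label{lem symbol}
Let $P\in\mc C$ have order at most $k$. Let $f\in\C[\xi]$ be homogeneous of degree $j\leq k$, or zero. Assume that for every
$\eta$ the endomorphism $P\hbar^k$ of $\K_\eta$ equals $\hbar^{k-j}u_\eta$, where the endomorphism $u_\eta$ acts on
$\K_\eta/\hbar\K_\eta$ as $f$. Then $P$ has order at most $j$, and its symbol of order $j$ is $f\Id$. In particular, if $P\hbar^k$
acts by zero on all $\K_\eta$, then $P=0$.
\end{lem}

\begin{proof}
The endomorphism $P\hbar^k$ acts on $\gr\N\ox\C(\xi)=\V^*\ox\C(\xi)$ by the symbol of $P$ of order $k$. Under Mukai's equivalence this
is its action on $\oplus_\eta\K_\eta/\hbar\K_\eta$. This proves the lemma for $j=k$. If $j<k$, then the symbol of order $k$ vanishes.
Since $\hbar$ is injective on $\K_\eta$, we may replace $k$ by $k-1$ and repeat. For the last statement take $j=0$ and $f=0$.
\end{proof}

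\subsection{Algebra $\B$}

Let $\B$ be the set of operators $P\in\mc C$ such that, for large $k$, the endomorphism $P\hbar^k$ of each $\K_\eta$ is the
multiplication by an element of $\cO_{M,\eta}$. It is a subalgebra of $\mc C$.

\begin{cor}
\label{cor central}
The algebra $\B$ lies in the center of $\mc C$. In particular, it is commutative, and its elements commute with $L$ and with every
operator that commutes with $L$.
\end{cor}

\begin{proof}
The commutator of an element of $\B$ and an element of $\mc C$ acts by zero on all $\K_\eta$. Apply Lemma \ref{lem symbol}.
\end{proof}

\section{Symbols of commuting operators}
\label{sec 5}

\subsection{Growth of cohomology}

\begin{lem}
\label{lem growth}
Let $\G$ be a graded sheaf on $M$ supported on $W$, and let $q>0$.
\begin{enumerate}
\item[(i)] If $\hbar\G=0$, then $\sum_{j\leq k}\dim H^q(\G)_j=O(k^{n-1})$ as $k\to\infty$.
\item[(ii)] In general, $\dim H^q(\G)_k=O(k^{n-1})$.
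\end{enumerate}
\end{lem}

\begin{proof}
In case (i), $\G$ is a coherent sheaf on $\hat A\times\fa^*$. So $H^q(\G)$ is a finitely generated graded $\C[\xi]$-module. By
\eqref{W0}, the support of $\G$ is finite over the set $\delta\ne0$. Hence $H^q(\G)$ is killed by a power of $\delta$, and the estimate
follows.

For (ii), the $\hbar$-power torsion of $\G$ has a finite filtration with quotients killed by $\hbar$. So by (i) we may assume that
$\hbar$ is injective on $\G$. Then $\G_k$ has a finite filtration with quotients $(\G/\hbar\G)_j$, $j\leq k$, and we use (i) again.
\end{proof}

\subsection{Count of symbols}

Let $\cH^q=\mc Ext^q(\K,\K)$ be the cohomology sheaves of the complex $R\mc Hom(\K,\K)$. They are graded sheaves supported on $W$.
Only finitely many of them are nonzero, since $M$ is smooth. Multiplication by functions defines a map $\cO_M\to\cH^0$.

Let $J\subset\cO_M$ be a graded ideal whose zero set contains none of the points $\eta$. An operator $P\in\mc C$ defines a section of
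$\cH^0$ over $\An$. We say that $P$ {\it belongs to} $J$ if this section lies in the image of $J$.

Let $\C[\xi]_j$ be the space of homogeneous polynomials of degree $j$. Denote by $G_j(J)\subset\C[\xi]_j$ the subspace of all $f$ such
that $f\Id$ is the symbol of order $j$ of an operator in $\B$ that has order at most $j$ and belongs to $J$.

\begin{thm}
\label{thm count}
We have $\ \sum_{j\leq k}\codim G_j(J)=O(k^{n-1})$.
\end{thm}

\begin{proof}
Let $\J\subset\cH^0$ be the image of $J$. Let $\bar\J$ be the quotient of $\J$ by its $\hbar$-power torsion, and set
$\G=\bar\J/\hbar\bar\J$. By Lemma \ref{lem inf}, the sheaves $\J$ and $\bar\J$ have the same stalk at $\eta$. This stalk is the image of
$\cO_{M,\eta}$ in $\End\K_\eta$. All the constants in the estimates below are independent of $k$.

\smallskip
{\it Step 1: lifting sections to endomorphisms.}
Consider the spectral sequence
\[
E_2^{r,q}=H^r(\cH^q)\ \Longrightarrow\ \on{Ext}^{r+q}(\K,\K).
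\]
The image of $\End\K$ in $H^0(\cH^0)$ is the common kernel of the differentials that leave the position $(0,0)$. Their targets are
subquotients of the spaces $H^r(\cH^{1-r})$ with $r\geq2$. By Lemma \ref{lem growth}\,(ii), the image has codimension $O(k^{n-1})$ in
degree $k$.

Let $C_k$ be the space of endomorphisms of $\K$ of degree $k$ whose image in $H^0(\cH^0)$ lies in $H^0(\J)$. Then the image of $C_k$ in
$H^0(\J)_k$ has codimension $O(k^{n-1})$. The cokernel of the map $H^0(\J)\to H^0(\bar\J)$ embeds in $H^1$ of the torsion of $\J$. Hence
the image $\bar C_k$ of $C_k$ in $H^0(\bar\J)_k$ also has codimension $O(k^{n-1})$.

\smallskip
{\it Step 2: leading terms.}
The exact sequences $0\to\bar\J_{j-1}\to\bar\J_j\to\G_j\to0$ give, by induction on $k$,
\[
\dim H^0(\bar\J)_k-\dim H^1(\bar\J)_k\ \geq\ \sum_{j\leq k}\big(\dim H^0(\G)_j-\dim H^1(\G)_j\big).
\]
By Lemma \ref{lem growth}\,(i) and Step 1,
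\[
\dim\bar C_k\ \geq\ \sum_{j\leq k}\dim H^0(\G)_j-O(k^{n-1}).
\]
Fix $k$. For $j\leq k$, let $T_j\subset H^0(\G)_j$ consist of the reductions modulo $\hbar$ of the sections $u\in H^0(\bar\J)_j$ such that
$\hbar^{k-j}u\in\bar C_k$. The spaces $T_j$ are the successive quotients of the filtration of $\bar C_k$ by divisibility by $\hbar$.
Therefore
\begin{equation}
\label{T}
\sum_{j\leq k}\codim T_j=O(k^{n-1}).
\end{equation}

\smallskip
{\it Step 3: scalar symbols.}
Consider the union of the zero set of $J$ and the support of the torsion of $\J$. It contains no point $\eta$. By \eqref{W0}, its intersection
with $W\cap M_0$ lies over a hypersurface in $\fa^*$. Outside that hypersurface, the identity of $\K$ defines a section $1$ of $\G$ of degree
zero. Clearing denominators, we obtain a nonzero homogeneous polynomial $g$, of some degree $c$, and a section $e\in H^0(\G)_c$ whose germ at
every $\eta$ is $g\cdot1$.

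Let $f\in\C[\xi]_{j-c}$ and assume that $fe\in T_j$. Then some element $P\hbar^k\in C_k$ acts on every $\K_\eta$ as $\hbar^{k-j}u_\eta$, where
$u_\eta\in\cO_{M,\eta}$ acts on $\K_\eta/\hbar\K_\eta$ as $fg$. The operator $P$ lies in $\B$ and belongs to $J$. By Lemma \ref{lem symbol}, it
has order at most $j$ and symbol $fg\Id$. Thus $fg\in G_j(J)$, and
\[
\codim G_j(J)\ \leq\ \codim T_j+\dim\C[\xi]_j-\dim\C[\xi]_{j-c}.
\]
It remains to sum over $0\leq j\leq k$ and use \eqref{T}.
\end{proof}

\subsection{Algebraic integrability}

\begin{thm}
\label{thm main}
Let $L$ be an operator of the form \eqref{L} with apparent poles. Then $\B$ is a commutative algebra of operators with poles only on $D$. Its
elements commute with $L$ and with every operator that commutes with $L$. Moreover:
\begin{enumerate}
\item[(i)] The scalar principal symbols of elements of $\B$ span a graded subspace of $\C[\xi]$ whose codimension in degrees at most $k$ is
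$O(k^{n-1})$.
\item[(ii)] There are a nonzero homogeneous polynomial $f$ and operators $P_0,\dots,P_n\in\B$ with the scalar principal symbols
$f,f\xi_1,\dots,f\xi_n$.
\end{enumerate}
\end{thm}

\begin{proof}
The first statements are Corollary \ref{cor central} and the inclusion $\B\subset\mc C$. Part (i) is Theorem \ref{thm count} for $J=\cO_M$.

Write $G_j=G_j(\cO_M)$. The polynomials $f\in G_j$ such that $f\xi_1,\dots,f\xi_n\in G_{j+1}$ form a subspace of $\C[\xi]_j$ of codimension at
most $\codim G_j+n\codim G_{j+1}$. The sum of these bounds over $j\leq k$ is $O(k^{n-1})$, while $\sum_{j\leq k}\dim\C[\xi]_j=\binom{k+n}{n}$.
Hence the subspace is nonzero for some $j$.
\end{proof}

\section{Functions on Bloch variety}
\label{sec 6}

\subsection{Bloch variety}
\label{sec Z}

By Lemma \ref{lem inf}, the function $\hbar$ is injective on $\K_\eta$, with a nonzero cokernel of finite length. So every irreducible component
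of $W$ through $\eta$ has dimension $n+1$ and does not lie in $M_0$. Let $Z$ be the intersection of $\An$ with the union of the components that
pass through the points $\eta$. We call $Z$ the {\it Bloch variety} of $L$. It is a closed algebraic subset of $\An$ of pure dimension $n$.

Let $\K_1$ be the restriction of $\K$ to $\An$. It corresponds to the $\D$-module $\N$ under Theorem \ref{thm FM}. Let $W_1\subset\An$ be the closed
subscheme defined by the kernel of the map $\cO_{\An}\to\cH^0|_{\An}$. Its underlying set is $W\cap\An$, and $\cO_{W_1}\subset\cH^0|_{\An}$.

The support of the module $\K_\eta[\hbar^{-1}]$ consists of the generic points of the components of $W$ through $\eta$. This has two consequences. At
the generic points of $Z$, the complex $\K_1$ is a sheaf placed in degree zero. An operator in $\mc C$ lies in $\B$ if and only if it acts on $\K_1$ at
these generic points as the multiplication by a function.

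Choose an affine open subscheme $X_0\subset W_1$, which is contained and dense in $Z$, with two properties:
\begin{enumerate}
\item[(a)] near $X_0$, the complex $\K_1$ is a sheaf placed in degree zero;
\item[(b)] the sheaf $\cH^0/\cO_{W_1}$ has no associated points in $X_0$ other than generic points of $X_0$.
\end{enumerate}
Let $Y\subset M$ be the closure of $\C^\times\cdot(W_1-X_0)$. Each irreducible component of $Y$ is not contained in $M_0$, and either has dimension at
most $n$ or lies in a component of $W$ that misses the points $\eta$. Hence $Y$ contains no point $\eta$.

By Theorem \ref{thm count}, there is an operator $P\in\B$ that has a nonzero scalar principal symbol and belongs to the ideal of $Y$. It acts on $\K_1$
locally as the multiplication by a function $b\in\cO(W_1)$, and $b$ vanishes outside $X_0$. If $j$ is the order of $P$, then $P\hbar^j$ acts invertibly on
every $\K_\eta$, by Nakayama's lemma. So $b$ is nonzero at the generic points of $Z$. Set
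\[
X=\{b\ne0\}\subset W_1 .
\]
This is an affine scheme, and it is open and dense in $Z$.

\subsection{Isomorphisms of algebras and modules}

For $x\in A-D$, let $\F_x$ be the fiber of the $\cO$-module $\N$ at $x$. By Lemma \ref{lem N}\,(ii), it is the space of distributions supported at $x$, that
is, of the functionals $\psi\mapsto(Q\psi)(x)$ with $Q\in\D\ox\V^*$. The algebra $\B$ acts on $\F_x$ by right multiplication. Let $\cP_x$ be the restriction
of the Poincar\'e bundle to $\{x\}\times\An$.

\begin{thm}
\label{thm iso}
There are an isomorphism of algebras and a compatible isomorphism of modules,
\[
\B[P^{-1}]\,\cong\,\cO(X),\qquad \F_x[P^{-1}]\,\cong\,H^0(X,\K_1\ox\cP_x).
\]
\end{thm}

\begin{proof}
Let $\G$ be one of the complexes $R\mc Hom(\K_1,\K_1)$ and $\K_1\ox\cP_x$. By Theorem \ref{thm FM} and base change, the hypercohomology $\mathbb H^0(\An,\G)$ is
the algebra opposite to $\mc C$ in the first case, and is $\F_x$ in the second.

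The cohomology sheaves of $\G$ are coherent sheaves on $W_1$, and $P$ acts on them as $b$. For a coherent sheaf on $W_1$, inverting $b$ in its cohomology gives
its cohomology on $X$. Since $X$ is affine, the hypercohomology spectral sequence shows that $\mathbb H^0(\An,\G)[P^{-1}]$ is the space of sections over $X$ of
the zeroth cohomology sheaf of $\G$. By (a), this gives the second isomorphism, and also identifies $\mc C[P^{-1}]$ with the algebra opposite to
$\End(\K_1|_X)$.

By (b), an operator in $\mc C$ lies in $\B$ if and only if it acts on $\K_1|_X$ as an element of $\cO(X)$. The operator $P$ acts as an invertible element of
$\cO(X)$. This gives the first isomorphism.
\end{proof}

\subsection{Eigenfunctions}

For $Q\in\B$ and a closed point $\chi\in X$, denote by $Q(\chi)$ the value at $\chi$ of the function corresponding to $Q$.

\begin{thm}
\label{thm eig}
Let $\chi\in X$ and $x\in A-D$. The formal solutions at $x$ of the system
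\begin{equation}
\label{eig}
Q\psi=Q(\chi)\,\psi,\qquad Q\in\B,
\end{equation}
are exactly the Taylor series of the functions in $E[\chi]$, and $E[\chi]\ne0$. In particular, every local solution extends to a meromorphic Bloch function with
multiplier $\chi$.
\end{thm}

\begin{proof}
The space of formal sections of $\V$ at $x$ is dual to $\F_x$. Since $P(\chi)\ne0$, Theorem \ref{thm iso} shows that the space of formal solutions of \eqref{eig} is
dual to the fiber of $\K_1\ox\cP_x$ at $\chi$.

By \eqref{E} and Theorem \ref{thm FM}, we have $E[\chi]=\Hom(\K_1,\cO_\chi)$. This space is dual to the fiber of $\K_1$ at $\chi$, which is nonzero, and $Q$ acts on it
as $Q(\chi)$. So Taylor expansion embeds $E[\chi]$ in the space of formal solutions, and the two spaces have the same dimension.
\end{proof}

\subsection{Regular representation}

\begin{thm}
\label{thm reg}
Assume that the line bundles $\cL_{\chi_1},\dots,\cL_{\chi_N}$, taken without their connections, are pairwise nonisomorphic. Then $\B$ is the algebra of all operators that
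commute with $L$. The Bloch variety has at most $N$ irreducible components. For given $x\in A-D$, the operator $P$ can be chosen so that $X$ is smooth,
$\dim E[\chi]=1$ for all $\chi\in X$, and the $\B[P^{-1}]$-module $\F_x[P^{-1}]$ is isomorphic to the regular representation of $\cO(X)$.
\end{thm}

\begin{proof}
By Lemma \ref{lem inf}, each $\K_\eta/\hbar\K_\eta$ is the residue field. So $\K_\eta$ is cyclic, that is, it is a quotient ring of $\cO_{M,\eta}$. In this ring the maximal
ideal is generated by the nonzerodivisor $\hbar$. Hence it is a discrete valuation ring.

It follows that every endomorphism of $\K_\eta$ is the multiplication by a function, so $\B=\mc C$. This algebra is commutative and contains the centralizer of $L$, so it
equals the centralizer. It also follows that exactly one component of $W$ passes through each $\eta$, and that at the generic points of $Z$ the scheme $W_1$ is reduced and
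$\K_1$ is a line bundle on it. Choose $X_0$ in Section \ref{sec Z} so small that it is smooth and $\K_1\ox\cP_x$ is a trivial line bundle on it. Then apply Theorems
\ref{thm iso} and \ref{thm eig}.
\end{proof}

\section{Lam\'e and KZB operators}
\label{sec 7}

\subsection{Conjecture of Chalykh, Etingof, and Oblomkov}

\begin{cor}
\label{cor CEO}
Every generalized Lam\'e operator $L$ is algebraically integrable. More precisely:
\begin{enumerate}
\item[(i)] The differential operators on $A$ with meromorphic coefficients that commute with $L$ form a commutative algebra $\B$.
\item[(ii)] The algebra $\B$ contains operators $L_1=L,L_2,\dots,L_n$ with algebraically independent constant principal symbols.
\item[(iii)] These operators lie in a finitely generated subalgebra $\B'\subset\B$ such that $\on{Spec}\B'$ is birational to the irreducible $n$-dimensional variety
$Z\subset\An$. The generic joint eigenspace of $\B'$ is one-dimensional and is spanned by a meromorphic Bloch function.
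\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{lem Lame}, the preceding results apply with $N=1$. Part (i) is contained in Theorem \ref{thm reg}. The symbols \eqref{symb} given by Theorem \ref{thm main}
generate the field $\C(\xi)$. So $n-1$ of them, together with the symbol of $L$, form a transcendence basis. This proves (ii).

For (iii), let $\B'$ be generated by $L_1,\dots,L_n$, the operator $P$, and the numerators of a finite set of generators of $\B[P^{-1}]=\cO(X)$. Then
$\B'[P^{-1}]=\cO(X)$. A joint eigenfunction of $\B'$ on which $P$ is nonzero is an eigenfunction of $\B$. Now use Theorems \ref{thm eig} and \ref{thm reg}.
\end{proof}

\subsection{Elliptic KZB operators}

Let $H_0$ be as in Section \ref{sec KZB}. The other KZB operators $H_1,\dots,H_r$ also act on the bundle \eqref{VKZB}, and they commute with $H_0$, see \cite{FW}. The
trigonometric limit of $H_0$ is algebraically integrable by \cite{ES}.

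\begin{cor}
\label{cor KZB}
For any $\g$, $V$, $\tau$, and $z_1,\dots,z_r$ with $V[0]\ne0$, Theorems \ref{thm main}, \ref{thm iso}, and \ref{thm eig} hold for $L=4\pi iH_0$. The operators
$H_0,H_1,\dots,H_r$ commute with $\B$ and preserve the finite-dimensional spaces $E[\chi]$.

Assume in addition that all weight subspaces of $V_1,\dots,V_r$ are one-dimensional and that $z_1,\dots,z_r$ are generic. Then the centralizer of $H_0$ is commutative and is
geometrized as in Theorem \ref{thm reg}. This applies to all tensor products of irreducible $\slt$-modules.
\end{cor}

\begin{proof}
The first part follows from Lemmas \ref{lem KZB} and \ref{lem N}\,(iii) and Corollary \ref{cor central}.

Let $v_s\in V_s$ be weight vectors of weights $\mu_s$ with $\sum_s\mu_s=0$. The vector $v_1\ox\dots\ox v_r$ spans a line subbundle of $\V$. By \eqref{VKZB}, its isomorphism
class is given by the point
\[
\sum_sz_s\mu_s\ \in\ \h^*/(\Lambda^*+\tau\Lambda^*),
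\]
where $\Lambda^*$ is the root lattice. For generic $z_1,\dots,z_r$, different sequences $(\mu_1,\dots,\mu_r)$ give different points. So Theorem \ref{thm reg} applies.
\end{proof}

\begin{rem}
The spaces $E[\chi]$ are elliptic counterparts of the spaces $E[\mu]$ of \cite{STV}. They are defined by $H_0$ alone and are preserved by the dynamical Bethe algebra. The module
$\N$ is canonical, so an element $w$ of the Weyl group maps $E[\chi]$ isomorphically onto $E[w\chi]$. This is the counterpart of the scattering matrix $E[\mu]\to E[-\mu]$.
\end{rem}

\end{document}
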